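\documentclass[11pt,a4paper,reqno,centertags]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\ev}{{\mathrm{ev}}}
\newcommand{\sZ}{{\mathsf Z}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\dl}{{\mathsf d}_\lambda}
\newcommand{\p}{{\mathbf p}}
\newcommand{\f}{{\mathbf f}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\zz}{{\mathfrak z}}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1}:}

\begin{document}
\begin{center}
{\LARGE\bf Gromov-Witten invariants of families of target curves via the cap.}
\end{center}
\begin{center}
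Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}

\begin{abstract}
We give a closed formula for the full descendant Gromov-Witten theory of an arbitrary family of smooth or nodal target curves, in all genera and degrees and with any relative conditions. It holds in the Chow groups of the fibre powers of the family. The partition function is a sum over partitions of exponentials of an explicit density, integrated along the fibres. As a consequence every descendant satisfies a Schr\"odinger equation built from the quantum dispersionless KdV Hamiltonians. Over the moduli space of stable curves the descendants of the unit are explicit polynomials in the $\kappa$ classes, with no boundary corrections.
\end{abstract}

\section*{Introduction}

Symplectic Field Theory \cite{EGH} and relative Gromov-Witten theory \cite{L1,L2} compute the invariants of a target by cutting it into pieces. When the target is a Riemann surface, each cut carries a Fock space, and the descendants of the K\"ahler class act on it as the Hamiltonians of the quantum dispersionless KdV hierarchy. Rossi \cite{R} used this picture to compute the primary potential of target curves and to write Schr\"odinger equations for these descendants, which he solved for $\PP^1$ up to degree $2$. Dubrovin \cite{D} solved the equations for the disk in all degrees.

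For one fixed smooth curve all the numerical invariants are determined by the work of Okounkov and Pandharipande. The descendants of the K\"ahler class are given by a sum over partitions \cite{OP1}, and the remaining ones are removed recursively by Virasoro constraints and their odd companions \cite{OP3}. Explicit solutions of these constraints were given by Nekrasov \cite{N} and, for the elliptic curve, by Buryak \cite{B}. The constraints have recently been extended to orbifold curves \cite{H}.

Less is known when the target moves, so that the invariants become cycle classes on the base of the family. Pandharipande and Tseng \cite{PT} treat the primary theory of local curves over the moduli space of stable curves by means of the Givental-Teleman classification. The work closest to ours is the wall-crossing of Nesterov \cite{Ne} and of Nesterov, Schimpf and Schmitt \cite{NSS}, which relates the cycles of stable maps to those of admissible covers, with Hodge integrals as correction terms. It retains the moduli of the domain curve, and its numerical form is a sum of Hodge integrals and integrals over Fulton-MacPherson spaces.

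\vspace{1cm}

In this paper we compute in closed form the full descendant theory of every family $\pi:\X\to B$ of smooth or nodal curves. Let $h$ be the genus of the fibres, let $\eta^1,\dots,\eta^m$ be ramification conditions along $m$ sections, and let $\theta$ be the first Chern class of the logarithmic tangent bundle of the fibres. For arbitrary classes $t_k$ on $\X$, inserted as $k$-th descendants, the partition function in degree $d$ is
$$\mathfrak Z_\pi(\bt)=\sum_{|\lambda|=d}\Big(\frac{\dim\lambda}{d!}\Big)^{2-2h}\ \prod_{j=1}^m\f_{\eta^j}(\lambda)\ \exp\Big(\pi_*\,\Phi_\lambda(\bt;\theta)\Big),$$
where $\f_\eta$ is the central character and $\Phi_\lambda(\bt;\epsilon)$ is a series which does not depend on the family. We prove the finer statement in which the positions of the marked points are not integrated out (Theorem \ref{main}), and we give a finite formula for every coefficient of $\Phi_\lambda$ (Theorem \ref{explicit}). A fixed curve sees only the terms of order $0$ and $1$ in $\epsilon$, and there we obtain the invariants already determined in \cite{OP3}. The higher terms govern the dependence on the moduli of the target. We do not compute the push-forwards to the moduli space of domain curves.

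The proof is an induction on the number of marked points. We make the image of one marked point a parameter of the family and split off a cap around it. Trading a descendant for a relative condition by such a degeneration is a standard device \cite{OP1,MP}. What makes it close up here is that the point moves and that all families are treated at once. We use neither Virasoro constraints nor wall-crossing. The inputs are the degeneration formula, the classical count of coverings, and the operator formula of Okounkov and Pandharipande for the equivariant cap \cite{OP2,OP3}.

\section{Relative Gromov-Witten preliminaries}

We fix here the notation and recall the two facts on which the induction rests. We work over $\mathbb C$, and all Chow and cohomology groups have rational coefficients.

By a \emph{family} $\pi=(\X\to B;q_1,\dots,q_m)$ we mean a flat proper family of connected nodal curves of arithmetic genus $h$, with $m\geq0$ disjoint sections in the smooth locus. The base $B$ is a separated, pure-dimensional Deligne-Mumford stack of finite type. The fibres need not be stable. We put
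$$\theta=-c_1\big(\omega_{\X/B}(q_1+\dots+q_m)\big).$$
For a finite set $I$, we denote by $\X^I$ the fibre power over $B$, and by $\theta_i$ the pull-back of $\theta$ from the $i$-th factor.

An \emph{expanded fibre} $Y$ is obtained from a fibre by inserting chains of projective lines at some of the nodes and at some of the $q_j$. Expanded fibres form a stack $\mathfrak T_\pi$, flat of relative dimension $0$ over $B$. Fix $d\geq0$ and partitions $\eta=(\eta^1,\dots,\eta^m)$ of $d$. Let $\Mb_{g,I}(\pi,\eta)$ be the moduli space of stable relative maps $f:C\to Y$ of degree $d$ to expanded fibres, with unordered profile $\eta^j$ over $q_j$ and with marked points indexed by $I$. The domain may be disconnected, and $g=1-\chi(\mathcal O_C)$. The virtual class is defined by an obstruction theory relative to the stack of expanded fibres. Its dimension is $\dim B+b+|I|$, where
$$b=2g-2+\sum_j\ell(\eta^j)-d(2h-2+m).$$
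For a tuple $k_I=(k_i)_{i\in I}$ of non-negative integers, we want to compute
\begin{equation}\label{Zdef}
\sZ_\pi(k_I;\eta)=\sum_g\ev_*\Big(\prod_{i\in I}\psi_i^{k_i}\cap[\Mb_{g,I}(\pi,\eta)]^{\mathrm{vir}}\Big)\ \in A_*(\X^I).
\end{equation}
The sum is finite, because $g$ is bounded below by stability and above by dimension. Different genera contribute in different dimensions, so no genus parameter is needed.

\vspace{1cm}

The first result is the degeneration formula in cycle form. Put $\zz(\mu)=|\mathrm{Aut}(\mu)|\prod_i\mu_i$.

\begin{thm}[\cite{L1,L2,AF}]\label{degeneration}
\begin{itemize}
\item[a)] The class (\ref{Zdef}) is the value on $[B]$ of a bivariant class for $\X^I\to B$, whose formation commutes with base change of the family.
\item[b)] Let $\pi$ be obtained from two families $\pi_1,\pi_2$ over $B$ by gluing their last sections. Then
$$\sZ_\pi(k_I;\eta_1,\eta_2)=\sum_{I=I_1\sqcup I_2}\ \sum_{|\mu|=d}\zz(\mu)\ \iota_*\Big(\sZ_{\pi_1}(k_{I_1};\eta_1,\mu)\times_B\sZ_{\pi_2}(k_{I_2};\eta_2,\mu)\Big),$$
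where $\iota:\X_1^{I_1}\times_B\X_2^{I_2}\to\X^I$ is the inclusion and $\times_B$ is the bivariant product.
\end{itemize}
\end{thm}

The constructions in these references are made relative to the stack of expansions, and we use them, as is customary, over a base. Part a) is then the functoriality of virtual pull-backs \cite{M}, and b) is the splitting property used for the universal curve in \cite{PT}.

\vspace{1cm}

The second result is the count of coverings. For partitions $\lambda,\mu$ of $d$, let $\chi^\lambda_\mu$ be the character of the symmetric group, and put
$$\dl=\frac{\dim\lambda}{d!},\qquad \f_\mu(\lambda)=\frac{\chi^\lambda_\mu}{\zz(\mu)\,\dl},\qquad w_\lambda=\dl^{\,2-2h}\prod_{j=1}^m\f_{\eta^j}(\lambda).$$
The orthogonality of characters reads
\begin{equation}\label{orth}
\sum_{|\mu|=d}\zz(\mu)\,\f_\mu(\lambda)\,\f_\mu(\lambda')=\dl^{-2}\,\delta_{\lambda\lambda'}.
\end{equation}

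\begin{thm}[\cite{OP1}]\label{hurwitz}
If $B$ is a point and $\X$ is smooth, then $\sZ_\pi(\emptyset;\eta)=\sum_{|\lambda|=d}w_\lambda$.
\end{thm}

\section{Cap potential}

The \emph{cap} is $\PP^1$ relative to $\infty$. Let $\mathbb C^*$ act on it with tangent weight $\epsilon$ at $0$, and let $[0]$ be the equivariant class of that point. Denote by $\langle\prod\tau_{k_i}(\gamma_i)\,|\,\mu\rangle\in\Q[\epsilon]$ the disconnected equivariant invariants, summed over the genus.

If $N$ is a line bundle on $B$, its projective completion, relative to the section at infinity, is a family of caps. By Theorem \ref{degeneration} a) its invariants are obtained by putting $\epsilon=c_1(N)$. Conversely, taking $N=\mathcal O(1)$ on a large projective space, we may treat the equivariant cap as a family.

By (\ref{orth}) there are unique polynomials $\langle\,\cdots\rangle_\lambda\in\Q[\epsilon]$ such that
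\begin{equation}\label{capcomp}
\Big\langle\prod_i\tau_{k_i}(\gamma_i)\,\Big|\,\mu\Big\rangle=\sum_{|\lambda|=d}\dl^{\,2}\,\f_\mu(\lambda)\ \Big\langle\prod_i\tau_{k_i}(\gamma_i)\Big\rangle_\lambda .
\end{equation}
The empty bracket $\langle\,\rangle_\lambda$ equals $1$. For non-empty $S$ we define $\phi_\lambda(k_S;\epsilon)$ recursively by
\begin{equation}\label{cumulant}
\Big\langle\prod_{i\in I}\tau_{k_i}([0])\Big\rangle_\lambda=\sum_{P}\ \prod_{S\in P}\epsilon^{|S|-1}\phi_\lambda(k_S;\epsilon),
\end{equation}
where $P$ runs over the set partitions of $I$. For the moment these are Laurent polynomials in $\epsilon$. Their generating series is
$$\Phi_\lambda(\bt;\epsilon)=\sum_{n\geq1}\frac1{n!}\sum_{k_1,\dots,k_n\geq0}\phi_\lambda(k_1,\dots,k_n;\epsilon)\,t_{k_1}\cdots t_{k_n}
=\epsilon\log\Big\langle\e^{\frac1\epsilon\sum_kt_k\tau_k([0])}\Big\rangle_\lambda .$$
In the next section we show that this series has no pole at $\epsilon=0$ and that it determines the theory of all families.

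\section{Descendant classes of a family}

For a set partition $P$ of $I$, let $\Delta_P:\X^P\to\X^I$ be the corresponding diagonal. Whenever the $\phi_\lambda$ involved are polynomials, we can define
$$\sD_{\pi,\lambda}(k_I)=\sum_P\Delta_{P*}\Big(\prod_{S\in P}\phi_\lambda(k_S;\theta_S)\cap[\X^P]\Big),\qquad \sD_{\pi,\lambda}(\emptyset)=[B].$$
We prove by induction on $|I|$, for all families and all relative conditions simultaneously, that $\phi_\lambda(k_I;\epsilon)$ is a polynomial and that
\begin{equation}\label{claim}
\sZ_\pi(k_I;\eta)=\sum_{|\lambda|=d}w_\lambda\,\sD_{\pi,\lambda}(k_I).
\end{equation}

\step{no marked points}
Let $f:C\to Y$ be a point of $\Mb_{g,\emptyset}(\pi,\eta)$, and let $R$ be the reduced preimage of the $q_j$. The integer $b$ is the degree of the line bundle
$$\omega_C(R)\otimes f^*\omega_Y(q_1+\dots+q_m)^{-1}.$$
On the normalization of a non-contracted component, the pull-back of logarithmic forms gives a non-zero section of this bundle. On a contracted component its degree is positive, by stability. Hence $b\geq0$.

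The terms of (\ref{Zdef}) with $b>0$ vanish for dimensional reasons. The term with $b=0$ is a locally constant multiple of $[B]$. By Theorem \ref{degeneration} a) the multiple can be computed on one fibre, and it does not change when this fibre is smoothed. So Theorem \ref{hurwitz} gives (\ref{claim}) for $I=\emptyset$.

\step{moving a marked point to the base}
Now let $I=\{1\}\sqcup J$, and assume the claim for smaller sets. Put $B'=\X$, thought of as the first factor of $\X^I$. The family $B'\times_B\X\to B'$ has a diagonal section. Knudsen's stabilization \cite{K}, which is a local construction, gives a family $\X'\to B'$ and a contraction
$$\rho:\X'\to B'\times_B\X .$$
It inserts a projective line where the diagonal meets a node or one of the $q_j$. The diagonal lifts to a section $\sigma$ which avoids the nodes and the lifted sections $q'_j$. Consider the two families
$$\pi'=(\X'\to B';q'_1,\dots,q'_m),\qquad \pi''=(\X'\to B';q'_1,\dots,q'_m,\sigma).$$
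Since $\rho$ preserves the logarithmic dualizing sheaf, their classes satisfy
\begin{equation}\label{thetas}
\theta'=\rho^*\theta,\qquad \theta''=\theta'-\sigma,\qquad \sigma^*\theta'=c_1(N_\sigma)=\theta_1 ,
\end{equation}
where $N_\sigma$ is the normal bundle. For every finite set $L$, the induced map $\rho_L:\X'^L\to B'\times_B\X^L$ is proper and birational.

Let $\sigma_1$ be the divisor $\sigma$ on the first factor of $\X'^I$, and let $\mathrm{pr}:\X'^I\to\X'^J$ be the projection. We claim that
\begin{equation}\label{moving}
\sZ_\pi(k_I;\eta)=\rho_{J*}\,\mathrm{pr}_*\big(\sigma_1\cap\sZ_{\pi'}(k_I;\eta)\big).
\end{equation}
Indeed, let $\mathfrak Y\to\mathfrak T_\pi$ be the universal expanded fibre with its nodes and relative points removed. It is smooth of relative dimension $1$. Given a point $y\in Y$ of $\mathfrak Y$, contract all the inserted lines which do not contain $y$. The result is the fibre of $\X'$ over the image of $y$ in $B'$, and $y$ becomes $\sigma$. This identifies $\mathfrak Y$ with $\mathfrak T_{\pi'}$.

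Therefore, before stability is imposed, the stack of maps for $\pi'$ is the base change of the stack of maps for $\pi$ along $\mathfrak Y\to\mathfrak T_\pi$. The obstruction theory is pulled back, so the virtual class is the smooth pull-back. The divisor $\ev_1^{-1}(\sigma)$ is the section of this smooth morphism on which $y$ is the image of the first marked point. Along this section the automorphism groups for $\pi$ and $\pi'$ agree, so the two stability conditions agree. Hence $\ev_1^{-1}(\sigma)=\Mb_{g,I}(\pi,\eta)$, and the Gysin pull-back of the virtual class for $\pi'$ is the virtual class for $\pi$. The $\psi$ classes correspond, and $\rho_J\circ\ev_J$ restricts to the evaluation map to $\X^I$. This proves (\ref{moving}).

\step{splitting off a cap}
Let $\mathcal W$ be the blow-up of $\X'\times\A^1$ along $\sigma\times\{0\}$, regarded as a family over $B'\times\A^1$. Over $1\in\A^1$ it is $\pi'$. Over $0$ it is $\pi''$ glued to the family of caps associated with $N_\sigma$. The proper transform of $\sigma\times\A^1$ meets the latter fibre only in the zero section of the cap.

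Intersect $\sZ_{\mathcal W}(k_I;\eta)$ with this proper transform on the first factor, and push forward to $\X'^J\times\A^1$. The restrictions of the resulting class over $0$ and over $1$ are equal. By (\ref{moving}) and Theorem \ref{degeneration} we obtain
$$\sZ_\pi(k_I;\eta)=\sum_{K\subset J}\sum_{|\mu|=d}\zz(\mu)\,\Big\langle\tau_{k_1}([0])\prod_{i\in K}\tau_{k_i}(1)\,\Big|\,\mu\Big\rangle\Big|_{\epsilon=\theta_1}\cap\ \rho_{J*}\,\sigma^K_*\,\sZ_{\pi''}(k_{J\setminus K};\eta,\mu).$$
Here $K$ is the set of the other points which go to the cap, and $\sigma^K:\X'^{J\setminus K}\to\X'^J$ places them at $\sigma$.

The classes $\sZ_{\pi''}$ have fewer than $|I|$ marked points, so the induction hypothesis applies to them, with weights $w_\lambda\f_\mu(\lambda)$. Put
$$c_\lambda(k_1,k_K;\epsilon)=\Big\langle\tau_{k_1}([0])\prod_{i\in K}\tau_{k_i}(1)\Big\rangle_\lambda\in\Q[\epsilon].$$
Summing over $\mu$ by (\ref{orth}) and (\ref{capcomp}), we get
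\begin{equation}\label{split}
\sZ_\pi(k_I;\eta)=\sum_\lambda w_\lambda\sum_{K\subset J}c_\lambda(k_1,k_K;\theta_1)\cap\rho_{J*}\,\sigma^K_*\,\sD_{\pi'',\lambda}(k_{J\setminus K}).
\end{equation}

\step{collecting the terms}
For a polynomial $\phi$, write $\bar\phi(\epsilon)=(\phi(\epsilon)-\phi(0))/\epsilon$. The difference $\phi(\theta')-\phi(\theta'-\sigma)$ is divisible by $\sigma$, and both $\theta'$ and $\sigma$ restrict to $\theta_1$ on the section. Hence (\ref{thetas}) gives
$$\phi(\theta'')\cap[\X']=\phi(\theta')\cap[\X']-\sigma_*\big(\bar\phi(\theta_1)\cap[B']\big),$$
and the same holds after any base change. Apply this to every block in $\sD_{\pi'',\lambda}$, and let $K'$ be the union of the blocks for which the second term is chosen. For $L\subset J$ this gives
$$\sD_{\pi'',\lambda}(k_L)=\sum_{K'\subset L}e_\lambda(k_{K'};\theta_1)\cap\sigma^{K'}_*\sD_{\pi',\lambda}(k_{L\setminus K'}),\qquad
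e_\lambda(k_{K'};\epsilon)=\sum_P\prod_{S\in P}\big(-\bar\phi_\lambda(k_S;\epsilon)\big),$$
where $P$ runs over the set partitions of $K'$.

Since $\rho$ is birational and $\theta'=\rho^*\theta$, we have $\rho_{L*}\sD_{\pi',\lambda}(k_L)=[B']\times_B\sD_{\pi,\lambda}(k_L)$. Moreover $\rho\circ\sigma$ is the diagonal, so the points of $K\sqcup K'$ are sent to the point $1$. With $\Delta_S:\X\to\X^S$ the small diagonal, (\ref{split}) becomes
\begin{equation}\label{collected}
\sZ_\pi(k_I;\eta)=\sum_\lambda w_\lambda\sum_{1\in S\subset I}\Delta_{S*}\big(\widetilde\phi_\lambda(k_S;\theta)\cap[\X]\big)\times_B\sD_{\pi,\lambda}(k_{I\setminus S}),
\end{equation}
where
$$\widetilde\phi_\lambda(k_S;\epsilon)=\sum_{K\sqcup K'=S\setminus\{1\}}c_\lambda(k_1,k_K;\epsilon)\,e_\lambda(k_{K'};\epsilon).$$
These are polynomials in $\epsilon$. They depend neither on the family nor on the points outside $S$. Formula (\ref{collected}) also holds, by the same proof, for every subset $I'\subset I$ containing $1$.

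\step{back to the cap}
To identify $\widetilde\phi_\lambda$, apply (\ref{collected}) to the equivariant cap, and integrate against $[0]$ on every factor. We have $[0]^s=\epsilon^{s-1}[0]$, and $\theta$ restricts to $\epsilon$ at $0$. Using (\ref{capcomp}) and (\ref{cumulant}), we find for $1\in I'\subset I$
$$\Big\langle\prod_{i\in I'}\tau_{k_i}([0])\Big\rangle_\lambda=\sum_{1\in S\subset I'}\epsilon^{|S|-1}\,\widetilde\phi_\lambda(k_S;\epsilon)\ \Big\langle\prod_{i\in I'\setminus S}\tau_{k_i}([0])\Big\rangle_\lambda .$$
This triangular system has a unique solution. By (\ref{cumulant}) the $\phi_\lambda(k_S;\epsilon)$ solve it too, so $\widetilde\phi_\lambda=\phi_\lambda$. Hence $\phi_\lambda(k_I;\epsilon)$ is a polynomial, and (\ref{collected}) is exactly (\ref{claim}). The induction is complete, and we have proved

\begin{thm}\label{main}
The $\phi_\lambda(k_S;\epsilon)$ are polynomials in $\epsilon$. For every family of smooth or nodal curves, every degree $d\geq0$ and all relative conditions $\eta$, the following holds in $A_*(\X^I)$:
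$$\sZ_\pi(k_I;\eta)=\sum_{|\lambda|=d}\Big(\frac{\dim\lambda}{d!}\Big)^{2-2h}\prod_{j=1}^m\f_{\eta^j}(\lambda)\ \sum_P\Delta_{P*}\Big(\prod_{S\in P}\phi_\lambda(k_S;\theta_S)\cap[\X^P]\Big).$$
\end{thm}

\vspace{1cm}

Now let $B$ be smooth. Let $t_0,t_1,\dots$ be linear combinations of classes in $H^*(\X)$, or in the operational Chow ring of $\X$, with formal variables as coefficients. Odd classes are given odd variables, so that the $t_k$ commute. The full descendant partition function is
$$\mathfrak Z_\pi(\bt)=\sum_{n\geq0}\frac1{n!}\sum_{k_1,\dots,k_n}\pi^n_*\Big((t_{k_1}\times\dots\times t_{k_n})\cap\sZ_\pi(k_1,\dots,k_n;\eta)\Big),$$
where $\pi^n:\X^n\to B$ is the projection. In Theorem \ref{main} each block $S$ contributes a factor $\pi_*\big(\phi_\lambda(k_S;\theta)\prod_{i\in S}t_{k_i}\big)$. The sum over set partitions therefore exponentiates, and we get

\begin{thm}\label{potential}
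$$\mathfrak Z_\pi(\bt)=\sum_{|\lambda|=d}w_\lambda\,\exp\Big(\pi_*\,\Phi_\lambda(\bt;\theta)\Big).$$
\end{thm}

\section{Fermionic calculus}

It remains to compute $\phi_\lambda$. We follow the conventions of \cite{OP1,OP2}. The fermionic Fock space of charge $0$ has a basis $v_\lambda$, the wedge product of particles at the positions $x_i=\lambda_i-i+\frac12$. We write $\langle v\rangle$ for the coefficient of $v_\emptyset$ in $v$. With $\varsigma(z)=\e^{z/2}-\e^{-z/2}$, put
$$\E_r(z)=\sum_{k\in\Z+\frac12}\e^{z(k-r/2)}:\psi_{k-r}\psi^*_k:+\frac{\delta_{r,0}}{\varsigma(z)},\qquad\alpha_1=\E_1(0).$$
Then $[\alpha_1,\E_r(z)]=\varsigma(z)\E_{r+1}(z)$. The operator $\E_0(z)$ is diagonal, with eigenvalues $\frac1z+\sum_{k\geq1}\p_k(\lambda)\frac{z^k}{k!}$, where
$$\p_k(\lambda)=\sum_{i\geq1}\Big[x_i^k-\big(-i+\tfrac12\big)^k\Big]+\frac{B_{k+1}(\frac12)}{k+1}$$
and $B_k$ is the Bernoulli polynomial. In particular $\p_1=d-\frac1{24}$. Finally, for $r\in\Z$ let $(a+1)_r=\Gamma(a+r+1)/\Gamma(a+1)$, and put
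$$\mathcal A(a,z)=\Big(\frac{\varsigma(z)}z\Big)^a\sum_{r\in\Z}\frac{\varsigma(z)^r}{(a+1)_r}\,\E_r(z).$$

\begin{thm}[{\cite[Section 3]{OP3}}]\label{operator}
The invariant $\langle\prod_{i=1}^n\tau_{k_i}([0])\,|\,\mu\rangle$ of the cap is the coefficient of $\prod_iz_i^{k_i+1}$ in
$$\sum_{|\lambda|=d}\frac{\chi^\lambda_\mu}{\zz(\mu)}\,\big\langle\mathcal A(\epsilon z_1,z_1)\cdots\mathcal A(\epsilon z_n,z_n)\,\e^{\alpha_1}v_\lambda\big\rangle .$$
\end{thm}

Comparing with (\ref{capcomp}), we see that $\langle\prod\tau_{k_i}([0])\rangle_\lambda$ is the same coefficient of
$$G_\lambda(a;z)=\dl^{-1}\big\langle\mathcal A(a_1,z_1)\cdots\mathcal A(a_n,z_n)\,\e^{\alpha_1}v_\lambda\big\rangle$$
at $a_i=\epsilon z_i$. Keep the $a_i$ independent for now. The coefficient of $z^j$ in $\mathcal A(a,z)$ lowers the size of a partition by at most $j+1$, and its entries are rational in $a$ and regular at $a=0$. So the coefficient of $\prod z_i^{j_i}$ in $G_\lambda$ is a rational function of the $a_i$, regular at the origin, which vanishes unless $\sum(j_i+1)\geq0$. It is therefore enough to compute it when the $a_i$ are positive integers.

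For a positive integer $a$ the commutation relation gives $\mathcal A(a,z)=a!\,z^{-a}\,\e^{\alpha_1}\E_{-a}(z)\e^{-\alpha_1}$, whence
\begin{equation}\label{integer}
G_\lambda(a;z)=\prod_i\frac{a_i!}{z_i^{a_i}}\cdot\dl^{-1}\big\langle\e^{\alpha_1}\E_{-a_1}(z_1)\cdots\E_{-a_n}(z_n)\,v_\lambda\big\rangle .
\end{equation}
We evaluate this by residues, as in Frobenius' classical computation of characters on a cycle. For $N$ large we have
$$\langle\e^{\alpha_1}v_\lambda\rangle=\dl=\frac{\prod_{i<j\leq N}(x_i-x_j)}{\prod_{i\leq N}\Gamma(x_i+N+\frac12)},\qquad\text{and we put}\qquad Q_\lambda(x)=\frac{\prod_{i\leq N}(x-x_i)}{\Gamma(x+N+\frac12)} .$$
The function $Q_\lambda$ does not depend on $N$, and its zeros are simple and are the $x_i$. The formula for $\dl$ is skew-symmetric in the $x_i$, so it also accounts for the signs arising when a wedge product is reordered.

The operator $\E_{-a}(z)$ moves one particle from $x_s=y-\frac a2$ to $y+\frac a2$, with weight $\e^{zy}$. This multiplies $\langle\e^{\alpha_1}v_\lambda\rangle$ by
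$$\frac{Q_\lambda(x_s+a)}{a\,Q'_\lambda(x_s)}=\frac1a\ \mathop{\mathrm{Res}}_{y=x_s+a/2}\ \frac{Q_\lambda(y+\frac a2)}{Q_\lambda(y-\frac a2)},$$
and it multiplies $Q_\lambda(x)$ by $(x-y-\frac a2)/(x-y+\frac a2)$. The ratio under the residue is a rational function of $y$ with no other poles. Writing $u_i=y_i+\frac{a_i}2$ and $v_i=y_i-\frac{a_i}2$, we obtain
\begin{equation}\label{residue}
\dl^{-1}\Big\langle\e^{\alpha_1}\prod_{i=1}^n\E_{-a_i}(z_i)\,v_\lambda\Big\rangle=\big[y_1^{-1}\cdots y_n^{-1}\big]\ \prod_i\frac{\e^{z_iy_i}}{a_i}\frac{Q_\lambda(u_i)}{Q_\lambda(v_i)}\ \prod_{i<j}\frac{(u_i-u_j)(v_i-v_j)}{(u_i-v_j)(v_i-u_j)} .
\end{equation}
Here each coefficient in $z$ is expanded in the region $|y_1|\gg\dots\gg|y_n|\gg1$.

To prove (\ref{residue}), apply $\E_{-a_n}(z_n)$ first, and use the formula for $n-1$ operators on each resulting partition. The change in $Q_\lambda$ produces the factors with $j=n$. After the coefficient in $y_1,\dots,y_{n-1}$ has been extracted, these factors are polynomial in $y_n$. So the sum over the particle which has moved is the sum of all finite residues in $y_n$, which is the coefficient of $y_n^{-1}$.

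By Cauchy's identity, the last product in (\ref{residue}), together with $\prod_i a_i^{-1}$, equals $\det\big[1/(u_i-v_j)\big]$. By Stirling's formula,
$$\log Q_\lambda(y)\sim y-y\log y-\tfrac12\log2\pi-\sum_{k\geq1}\frac{\p_k(\lambda)}{k\,y^k}.$$
Hence $Q_\lambda(y+\frac a2)/Q_\lambda(y-\frac a2)=y^{-a}R_\lambda(y,a)$, where
\begin{equation}\label{Rdef}
R_\lambda(y,a)=\exp\left(\sum_{j\geq1}\frac{(a/2)^{2j+1}}{j(2j+1)\,y^{2j}}+\sum_{k\geq1}\frac{\p_k(\lambda)}k\Big[\big(y-\tfrac a2\big)^{-k}-\big(y+\tfrac a2\big)^{-k}\Big]\right)
\end{equation}
is a series in $1/y$ with coefficients polynomial in $a$. For every $j\in\Z$ we also have
$$\frac{a!}{z^a}\,[y^{-1}]\ \e^{zy}\,y^{-a}\,y^{-j-1}=\frac{z^j}{(a+1)_j}.$$
Let $\mathcal L$ be the linear map defined by
\begin{equation}\label{Ldef}
\mathcal L\Big(\prod_iy_i^{-j_i-1}\Big)=\prod_i\frac{z_i^{j_i}}{(a_i+1)_{j_i}} .
\end{equation}
Then (\ref{integer}) and (\ref{residue}) give
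$$G_\lambda(a;z)=\mathcal L\left(\prod_iR_\lambda(y_i,a_i)\ \det\Big[\frac1{y_i-y_j+\frac12(a_i+a_j)}\Big]\right).$$
The coefficient of $\prod z_i^{j_i}$ on either side is rational in the $a_i$. So the identity holds for all $a_i$, and we may put $a_i=\epsilon z_i$. Expanding the determinant according to the cycles of a permutation gives a sum over set partitions. Comparing it with (\ref{cumulant}), we get

\begin{thm}\label{explicit}
With $R_\lambda$ and $\mathcal L$ given by (\ref{Rdef}) and (\ref{Ldef}), and with $a_i=\epsilon z_i$,
$$\phi_\lambda(k_1,\dots,k_n;\epsilon)=(-\epsilon)^{1-n}\ \Big[\prod_iz_i^{k_i+1}\Big]\ \mathcal L\left(\sum_c\ \prod_{i=1}^n\frac{R_\lambda(y_i,a_i)}{y_i-y_{c(i)}+\frac12(a_i+a_{c(i)})}\right).$$
The sum is over the $n$-cycles $c\in S_n$, and the expansion is in the region $|y_1|\gg\dots\gg|y_n|\gg1$.
\end{thm}

Only monomials with $j_i\leq k_i+1$ and $\sum(j_i+1)\geq0$ contribute, so the formula is finite. The functions $\p_k$ on the set of all partitions are algebraically independent \cite{OP1}. Together with Theorem \ref{main}, this shows that $\phi_\lambda(k_1,\dots,k_n;\epsilon)$ is the value at $\lambda$ of a unique polynomial in $\Q[\epsilon,\p_1,\p_2,\dots]$.

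\begin{ex}\label{onepoint}
For $n=1$ we apply $\mathcal L$ to
$$\frac{R_\lambda(y,a)}a=\frac1a+\frac{\p_1+a^2/24}{y^2}+\frac{\p_2}{y^3}+\frac{\p_3+\frac a2\p_1^2+O(a^2)}{y^4}+\frac{\p_4+O(a)}{y^5}+\dots$$
and find
\begin{align*}
\phi_\lambda(0;\epsilon)&=\p_1,\qquad\qquad \phi_\lambda(1;\epsilon)=\frac{\p_2}2-\epsilon\,\p_1,\qquad\qquad
\phi_\lambda(2;\epsilon)=\frac{\p_3}6-\frac34\,\epsilon\,\p_2+\epsilon^2d,\\
\phi_\lambda(3;\epsilon)&=\frac{\p_4}{24}+\epsilon\Big(\frac{\p_1^2}{12}-\frac{11}{36}\,\p_3\Big)+\frac78\,\epsilon^2\p_2-\epsilon^3d .
\end{align*}
At $\epsilon=0$ the theorem gives $\phi_\lambda(k;0)=\p_{k+1}/(k+1)!$ and $\phi_\lambda(k,l;0)=\p_{k+l}/(k!\,l!)$, with $\p_0=0$. As a check, $\phi_\emptyset(3;\epsilon)=-\epsilon/480$, in agreement with $\int_{\Mb_{2,1}}\psi^3\lambda_1=1/480$.
\end{ex}

\section{Schr\"odinger equations for all descendants}

The boson-fermion correspondence sends $v_\lambda$ to the Schur function $s_\lambda(p_1,p_2,\dots)$. Under it, the coefficient of $z^{k+1}$ in $\E_0(z)$ becomes the $k$-th quantum dispersionless KdV Hamiltonian $\mathbf H_k$ of \cite{R}, at $\hbar=1$ and with vanishing zero mode. Thus
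$$\mathbf H_k\,s_\lambda=\frac{\p_{k+1}(\lambda)}{(k+1)!}\,s_\lambda .$$
Let $\widehat\Phi(\bt;\epsilon)$ be the operator obtained from $\Phi_\lambda(\bt;\epsilon)$ by replacing each $\p_k$ with $k!\,\mathbf H_{k-1}$. No ordering is needed, since the Hamiltonians commute.

Consider a family with $m\geq1$ over a smooth base. Multiply $\mathfrak Z_\pi(\bt)$ by $p_{\eta^1}=\prod_ip_{\eta^1_i}$, sum over $\eta^1$, and call the result $\mathfrak Z_\pi(\bt;p)$. Since $\sum_\mu\f_\mu(\lambda)p_\mu=s_\lambda/\dl$, Theorem \ref{potential} is the expansion of this wave function in eigenvectors of the $\mathbf H_k$. We get

\begin{thm}\label{schrodinger}
For every such family,
$$\mathfrak Z_\pi(\bt;p)=\exp\Big(\pi_*\widehat\Phi(\bt;\theta)\Big)\,\mathfrak Z_\pi(0;p).$$
In particular, if $s$ is the coefficient of a class $\gamma$ in $t_k$, then
$$\frac{\partial}{\partial s}\,\mathfrak Z_\pi(\bt;p)=\pi_*\Big(\gamma\,\frac{\partial\widehat\Phi}{\partial t_k}(\bt;\theta)\Big)\,\mathfrak Z_\pi(\bt;p).$$
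\end{thm}

For a fixed curve and $t_k=s_k\omega$, where $\omega$ is the class of a point, we have $\pi_*\widehat\Phi=\sum_ks_k\mathbf H_k$. This is the case treated in \cite{R,D}. The theorem shows that the descendants of the unit and of the odd classes are governed by the same commutative algebra, for a moving target as well as a fixed one.

\section{Descendant potential of a fixed curve and of the universal curve}

We finish by writing out Theorem \ref{potential} in the two basic cases.

\step{a fixed curve}
Let $X$ be smooth of genus $h$, with $m$ relative points. Then $\theta=(2-2h-m)\,\omega$. Write $t_k=t^0_k+\xi_k+t^1_k\omega$, where $\xi_k$ is the component in $H^1(X)$. Taylor's formula for $\Phi_\lambda(\bt;\theta)$ stops at the second order, and gives
$$\mathfrak Z_X(\bt)=\sum_{|\lambda|=d}w_\lambda\exp\left((2-2h-m)\frac{\partial\Phi_\lambda}{\partial\epsilon}+\sum_kt^1_k\frac{\partial\Phi_\lambda}{\partial t_k}+\frac12\sum_{k,l}\Big(\int_X\xi_k\xi_l\Big)\frac{\partial^2\Phi_\lambda}{\partial t_k\partial t_l}\right),$$
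with all derivatives evaluated at $(\bt^0;0)$. At $\bt^0=0$, Example \ref{onepoint} turns this into Theorems 1 and 2 of \cite{OP3}.

\begin{rem}
Orbifold targets reduce to their caps. Take roots of orders $r_1,\dots,r_s$ along further disjoint sections $o_1,\dots,o_s$ of a family, and degenerate to the normal cones of these sections. By the orbifold degeneration formula \cite{AF}, Theorem \ref{potential} and (\ref{orth}), the partition function is
$$\sum_{|\lambda|=d}w_\lambda\,\exp\Big(\pi_*\Phi_\lambda\big(\bt;\theta-\textstyle\sum_a o_a\big)\Big)\ \prod_a\mathrm{Cap}^{r_a}_\lambda .$$
Here $\mathrm{Cap}^{r_a}_\lambda$ is the component, in the sense of (\ref{capcomp}), of the partition function of the cap with an $r_a$-th root at $0$. It is evaluated at $\epsilon=c_1(N_{o_a})$, with the insertions $o_a^*\bt$ and the twisted insertions at $o_a$. We do not compute these factors. For a fixed orbifold curve they are given by the operator formula of \cite{H}.
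\end{rem}

\step{the universal curve}
Let $B=\Mb_{h,m}$ with $2h-2+m>0$. Then $\pi_*\theta^{j+1}=(-1)^{j+1}\kappa_j$, where $\kappa_0=2h-2+m$. Write $\Phi_\lambda=\sum_j\Phi_{\lambda,j}(\bt)\,\epsilon^j$. Taking the $t_k$ to be multiples of the unit, we get

\begin{thm}\label{kappa}
In the Chow ring of $\Mb_{h,m}$, the partition function of the descendants of the unit is
$$\mathfrak Z_\pi(\bt)=\sum_{|\lambda|=d}\Big(\frac{\dim\lambda}{d!}\Big)^{2-2h}\prod_{j=1}^m\f_{\eta^j}(\lambda)\ \exp\Big(\sum_{j\geq0}(-1)^{j+1}\,\Phi_{\lambda,j+1}(\bt)\,\kappa_j\Big).$$
\end{thm}

Exponentials of $\kappa$ classes are what Teleman's classification \cite{T} leads one to expect. For a general semisimple theory they come with $\psi$ classes and a sum over the boundary strata, and the theorem says that here both are absent. For instance, Example \ref{onepoint} gives
\begin{align*}
\langle\tau_2(1)\rangle_\pi&=\sum_\lambda w_\lambda\Big(\frac34\,\p_2\,\kappa_0+d\,\kappa_1\Big),\\
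\langle\tau_3(1)\rangle_\pi&=\sum_\lambda w_\lambda\Big(\Big(\frac{11}{36}\,\p_3-\frac1{12}\,\p_1^2\Big)\kappa_0+\frac78\,\p_2\,\kappa_1+d\,\kappa_2\Big).
\end{align*}
The terms in $\kappa_0$ agree with the Virasoro rules of \cite{OP3} for removing $\tau_2(1)$ and $\tau_3(1)$. The other terms vanish on any fixed curve and are not seen by those rules, while Theorem \ref{explicit} computes them to all orders.

\end{document}
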